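\documentclass[twoside,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\A{{\mathcal A}}
\def\C{{\mathcal C}}
\def\K{{\mathcal K}}
\def\T{{\mathcal T}}
\def\Ov{{\mathcal O}}
\def\lam{\lambda}
\def\om{\omega}
\def\ep{\varepsilon}
\def\vol{{\rm vol}}
\def\dist{{\rm dist}}
\def\Sim{{\rm Sim}}
\def\SO{{\rm SO}}
\def\wh{\widehat}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}
\title[Products of substitution tiling systems]{Invariant measures for products of substitution tiling systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
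We study substitution tilings of $\R^d$ whose tiles occur in a dense set of orientations, such as the quaquaversal tilings of Conway and Radin. We assume a spectral gap for the orientations, which holds for algebraic rotations when $d=3$ or $d\ge5$. We prove that the translation action then has the rigidity that Ratner discovered for horocycle flows. An ergodic joining with an arbitrary measure-preserving action is either the product or has finite fibres over that action. On a product of two tiling spaces, every ergodic measure other than the product comes from a commensurability between the substitutions, and longer products reduce to pairs. In particular, systems with multiplicatively independent expansion factors are disjoint. Up to a translation, every measurable factor map between two of the systems commutes with rotations and intertwines powers of the substitutions.
\end{abstract}
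\maketitle

\section{Introduction}

We study self-similar tilings of $\R^d$ whose tiles are allowed to rotate. The data are finitely many convex polytopes, called {\em prototiles}, a number $\lam>1$, and a {\em substitution} $\om$. The substitution cuts each prototile, enlarged by the factor $\lam$, into rigid copies of the prototiles. Repeating this $n$ times produces the {\em supertiles} of level $n$. We write $X_\om$ for the compact space of tilings of $\R^d$ grouped into supertiles of all levels; Section 2 has the definitions. Translations, rotations and the substitution all act on $X_\om$. Unless we say otherwise, the words ``invariant'' and ``ergodic'' refer to translations alone.

Pass from a tile to one of its pieces, chosen with probability proportional to volume. This is a random walk on types and orientations. We say that $\om$ has a {\em spectral gap} if the powers of its transition operator on $L^2$ converge in norm to the projection on the constants. By theorems of Bourgain and Gamburd \cite{BG} and Benoist and de Saxc\'e \cite{BS}, this holds when $d=3$ or $d\ge5$, the substitution is primitive, and its rotations are algebraic and generate a dense subgroup of $\SO(d)$ (Proposition~\ref{prop-gap}). The best known example is the quaquaversal substitution of Conway and Radin \cite{CR}. A substitution with a spectral gap has a unique invariant probability measure $\mu_\om$.

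Cortez and Solomyak \cite{CS} described the invariant measures of non-primitive substitutions with finitely many tiles up to translation. In their closing remarks they compared tiling flows with horocycle flows, the substitution playing the part of the geodesic flow. The questions they raised on second-order ergodic theorems and on recognizability were taken up in \cite{MS} and \cite{Wa}. Here we pursue the comparison itself. Ratner \cite{Ra1,Ra2} proved that a non-trivial ergodic joining of a horocycle flow with any ergodic flow is a finite extension of the latter. She also proved that non-trivial ergodic joinings of two horocycle flows come from commensurable lattices. We show that both statements have counterparts for tilings.

Recall that a {\em joining} of two probability-preserving actions is a measure on their product which has the given marginals and is invariant under the diagonal action.

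\medskip
\noindent{\bf Theorem A.} {\em Let $\om$ be a substitution with a spectral gap, and let $(Y,\nu)$ be any measure-preserving action of $\R^d$ on a standard probability space. Then every ergodic joining of $Y$ and $X_\om$ other than $\nu\times\mu_\om$ is carried by a set whose fibres over $Y$ are finite.}
\medskip

In particular, every non-trivial measurable factor of $X_\om$ is finite-to-one. Thus the values of a single non-constant measurable function along an orbit almost surely determine the whole tiling, up to finitely many possibilities.

When $Y$ is also a tiling system, much more can be said. Superimposing two tilings cuts space into {\em overlaps}, that is, intersections of a tile of one with a tile of the other. If the two expansion factors agree, overlaps subdivide into overlaps. The product of the two systems is then governed by a substitution which is far from primitive and has a continuum of prototiles. For finitely many prototiles up to translation, \cite[Theorem A]{CS} places every ergodic probability measure on a primitive component. The next theorem gives a similar picture for products, with the product measure as the only exception. We say that $\om$ has {\em finite patch complexity} (FPC) if, up to rigid motions, it has finitely many patches of each bounded diameter.

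\medskip
\noindent{\bf Theorem B.} {\em Let $\om$ and $\om'$ be substitutions in $\R^d$ with spectral gaps and with expansion factors $\lam$ and $\lam'$. Let $J$ be an ergodic invariant probability measure on $X_{\om'}\times X_\om$ other than $\mu_{\om'}\times\mu_\om$. Then there are integers $p,q\ge1$ with $\lam^p=(\lam')^q$ such that the following holds after the second coordinate is translated by a fixed vector.
\begin{enumerate}
\item[(i)] $J$ is invariant under all rotations and under $(\om')^q\times\om^p$.
\item[(ii)] All overlaps of $J$-almost every pair belong to a fixed countable set $\Ov$ of congruence classes. For each $\ep>0$, only finitely many of these classes have volume at least $\ep$.
\item[(iii)] If $\om$ or $\om'$ has FPC, then $\Ov$ is finite, the substitution induced on $\Ov$ is primitive, and $J$ is the canonical measure of that substitution.
\end{enumerate}}
\medskip

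It follows that $X_{\om'}\times X_\om$ is uniquely ergodic when $\log\lam/\log\lam'$ is irrational. It also follows that a measurable map which commutes with translations must, up to a translation, respect rotations and the hierarchical structure (Corollary~\ref{cor-maps}). Longer products carry nothing new.

\medskip
\noindent{\bf Theorem C.} {\em Let $\om_1,\ldots,\om_k$ be substitutions in $\R^d$ with spectral gaps, and let $J$ be an ergodic invariant probability measure on $X_{\om_1}\times\cdots\times X_{\om_k}$. Then $\{1,\ldots,k\}$ splits into blocks such that $J$ is the product of its marginals on the blocks, and any two coordinates in the same block are joined as in Theorem B.}
\medskip

All three theorems rest on one estimate, Theorem~\ref{th-key}. It says that a supertile is almost orthogonal to every copy of itself which is displaced by much more than one tile and by much less than its own diameter. Mixing gives this for translations, on average over the orientation of the supertile. We need it for each individual displacement. A large correlation would force the Fourier transform of the supertile to concentrate on a sparse set of frequencies, and the spectral gap forbids this.

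\medskip
{\bf Remarks.} 1. The earlier rigidity results for tilings that are closest to ours are topological. Holton, Radin and Sadun \cite{HRS} showed that conjugacies between pinwheel-like systems are generalized sliding block codes. Cortez and Durand \cite{CD} deduced multiplicative dependence of the expansion factors from a common non-periodic topological factor. Measurable results for symbolic substitutions include \cite{JRS} on Chacon's system and \cite{HP} on homomorphisms in the constant length case. We know of no earlier classification of joinings for tilings with infinitely many orientations.

2. Several ideas are borrowed. Deriving finiteness of joinings from mixing inside a few large towers follows the theory of finite rank mixing transformations \cite{Ki}, although our towers come in a continuum of orientations. Applying a spectral gap on spheres of frequencies comes from the work of Lindenstrauss and Varj\'u \cite{LV} on self-similar measures. Renormalizing a joining is Ratner's strategy, and overlaps were used in \cite{So}. Lemma~\ref{lem-three} is modelled on \cite{RT}.

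3. Some hypothesis on the orientations is needed. Theorem A fails for the chair tiling, which has a torus as a factor. Our method does not apply in the plane, so it leaves the pinwheel tiling open.

\medskip
Section 2 sets up the tiling spaces and their measures. The correlation estimate is proved in Section 3, and Theorem A in Section 4. Section 5 contains the proofs of Theorems B and C. Examples and questions are collected in Section 6, and the Appendix verifies the spectral gap.

\section{Preliminaries}

Throughout, $d\ge3$ and $G=\SO(d)$, with its Haar probability measure. We write $B_r(x)$ for the closed ball and put $\chi_\xi(z)=\exp(2\pi i\,\xi\cdot z)$. The distance between affine maps $z\mapsto Lz+v$ and $z\mapsto L'z+v'$ is $\|L-L'\|+|v-v'|$, and $|h|$ is the distance from $h$ to the identity. The letter $C$ denotes constants that may depend on the substitutions and on the test function under consideration.

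\subsection{Tiles and substitutions.}
Let $\Sim$ be the group of maps $g(z)=sAz+v$ with $s>0$, $A\in G$ and $v\in\R^d$. We call $s$ the ratio of $g$ and $A_g=A$ its orientation. A {\em rigid motion} is an element of ratio one.

Fix a finite set $\A$ of types and, for each $a\in\A$, a convex polytope $P_a$ with non-empty interior. A {\em tile} is a pair $t=(a,g)$ with $g\in\Sim$. Its support is $gP_a$, and its {\em size} is the ratio of $g$. We use the same letter for a tile and its support. The group $\Sim$ acts on tiles by $h(a,g)=(a,hg)$. A {\em tiling} is a set of tiles of the same size which cover $\R^d$ and have disjoint interiors.

\begin{definition}
A {\em substitution} $\om$ with expansion factor $\lam>1$ consists of a finite directed graph on $\A$, multiple edges allowed, and a map $S_e\in\Sim$ of ratio $1/\lam$ for each edge $e$. Let $\tau(e)$ be the endpoint of $e$. We require that, for each $a$, the polytopes $S_eP_{\tau(e)}$ with $e$ starting at $a$ have disjoint interiors and union $P_a$. The tiles $(\tau(e),gS_e)$ are the {\em children} of $(a,g)$. The substitution is {\em primitive} if the adjacency matrix of the graph is primitive.
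\end{definition}

Let $W_j(a)$ be the set of paths of length $j$ starting at $a$. For $w=e_1\cdots e_j$ in $W_j(a)$, with endpoint $\tau(w)$, write
$$
S_w(z)=S_{e_1}\cdots S_{e_j}(z)=\lam^{-j}R_wz+y_w,\qquad
p_w=\frac{\vol(S_wP_{\tau(w)})}{\vol(P_a)} .
$$
The numbers $p_w$ are the path probabilities of a Markov chain on $\A$. If $\om$ is primitive, this chain has a unique stationary distribution $\kappa$, which is positive.

\subsection{The spectral gap.}
Let $\om$ be primitive, and give $\A\times G$ the product of $\kappa$ and Haar measure. Define
$$
Q\phi(a,A)=\sum_{e\in W_1(a)}p_e\,\phi(\tau(e),AR_e),\qquad \Pi\phi=\int\phi .
$$

\begin{definition}
A substitution has a {\em spectral gap} if it is primitive and the norms $\gamma_j=\|Q^j-\Pi\|$ on $L^2(\A\times G)$ tend to zero.
\end{definition}

In that case types and orientations equidistribute:
\begin{equation}\label{eq-equi}
Q^j\phi\to\Pi\phi\quad\mbox{uniformly, for every continuous }\phi .
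\end{equation}
Indeed, by the Peter--Weyl theorem it suffices to treat functions $\phi$ for which all the $\phi(a,\cdot)$ are combinations of matrix coefficients of one finite-dimensional representation. These form a finite-dimensional $Q$-invariant space, on which all norms are equivalent.

\subsection{Hierarchies.}
A {\em hierarchy} is a sequence $\T=(\T_n)_{n\ge0}$, where $\T_n$ is a tiling by tiles of size $\lam^n$ and consists of the children of the tiles of $\T_{n+1}$. We view tilings as closed subsets of $\A\times\Sim$, with the Chabauty--Fell topology. The set $X=X_\om$ of hierarchies is then compact and metrizable, and rigid motions act on it continuously. The substitution acts as the homeomorphism whose inverse is $\om^{-1}\T=(\lam^{-1}\T_{n+1})_{n\ge0}$. It commutes with rotations, and
\begin{equation}\label{eq-comm}
\om^{-1}(\T-x)=\om^{-1}\T-\lam^{-1}x .
\end{equation}
The usual tiling space is the factor of $X$ obtained by keeping only the types and supports of the tiles of $\T_0$. Invariant measures on products of such factors lift to products of the spaces $X$. For this reason we never need recognizability. The FPC property refers to the finite subsets of the tilings $\T_0$.

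A hierarchy is {\em regular} if every bounded set lies in a single tile of some $\T_n$. If the origin is not on the boundary of a tile of $\T_n$, we write the tile of $\T_n$ that contains it as
$$
t_n(\T)=\bigl(a_n,\ z\mapsto\lam^nA_n(z-x_n)\bigr),\qquad A_n\in G,\quad x_n\in P_{a_n}.
$$
By Fubini's theorem these coordinates are defined almost everywhere, for every invariant measure. If $x_{n+1}\in S_eP_{\tau(e)}$ with $e\in W_1(a_{n+1})$, then
\begin{equation}\label{eq-down}
(a_n,A_n,x_n)=(\tau(e),\,A_{n+1}R_e,\,S_e^{-1}x_{n+1}).
\end{equation}
A regular hierarchy is determined by its tiles $t_n$.

\subsection{Invariant measures.}
We write every action of $\R^d$ as $\zeta\mapsto\zeta-x$, and assume it jointly measurable.

\begin{lemma}\label{lem-avg}
Let $\R^d$ act on a probability space $(\Omega,J)$, preserving $J$. Suppose that each $\zeta\in\Omega$ comes with a sequence of decompositions of $\R^d$ into convex polytopes, each refining the next, which depend measurably and equivariantly on $\zeta$. Let $D_n(\zeta)$ be the cell of the $n$-th decomposition containing the origin. For bounded measurable $\Phi$ put
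$$
E_n\Phi(\zeta)=\frac1{\vol(D_n(\zeta))}\int_{D_n(\zeta)}\Phi(\zeta-x)\,dx .
$$
Then $\int E_n\Phi\,dJ=\int\Phi\,dJ$. If $J$ is ergodic and the cells $D_n$ almost surely exhaust $\R^d$, then $E_n\Phi\to\int\Phi\,dJ$ almost everywhere.
\end{lemma}

\begin{proof}
The map $(\zeta,x)\mapsto(\zeta-x,-x)$ preserves $J\times\vol$, the condition $x\in D_n(\zeta)$, and the volume of that cell. Hence $E_n$ is self-adjoint. It is also positive and idempotent, and it fixes the constants, so it is a conditional expectation. Since $E_nE_{n+1}=E_{n+1}$, the sequence $E_n\Phi$ is a reverse martingale and converges almost everywhere. If the cells exhaust $\R^d$, then for each $x$ we have $E_n\Phi(\zeta-x)=E_n\Phi(\zeta)$ for all large $n$. So the limit is invariant.
\end{proof}

Apply the first assertion to functions of $(a_n,A_n,x_n)$. It shows that, for every invariant probability measure on $X$, the point $x_n$ is uniformly distributed in $P_{a_n}$ given $(a_n,A_n)$. Therefore $t_n$ contains $B_r(0)$ with probability $1-O(r\lam^{-n})$, and almost every hierarchy is regular.

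The next lemma is standard; compare \cite{Rad}.

\begin{lemma}\label{lem-mu}
Let $\om$ be primitive. There is a unique probability measure $\mu=\mu_\om$ on $X$ such that, for every $n$, the pair $(a_n,A_n)$ has law $\kappa\times{\rm Haar}$ and $x_n$ is conditionally uniform in $P_{a_n}$. It is invariant under rigid motions and under $\om$. If $\om$ has a spectral gap, then $\mu$ is the only invariant probability measure, and it is mixing.
\end{lemma}

We call $\mu_\om$ the {\em canonical measure} of $\om$.

\begin{proof}
The prescribed laws are consistent by (\ref{eq-down}), and the resulting nested tiles almost surely exhaust $\R^d$. This defines $\mu$. Invariance under $G$ and $\om$ is clear. Outside an event of probability $O(\lam^{-n})$, replacing $\T$ by $\T-v$ only adds $\lam^{-n}A_n^{-1}v$ to $x_n$. So the laws of $t_n(\T)$ and $t_n(\T-v)$ differ by $O(\lam^{-n})$ in total variation. Since $t_n$ determines $t_\ell$ for $\ell\le n$, the measure $\mu$ is invariant.

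Suppose that $\om$ has a spectral gap. For any invariant probability measure, $\phi(a_\ell,A_\ell)$ and $Q^{n-\ell}\phi(a_n,A_n)$ have the same integral. Letting $n\to\infty$ in (\ref{eq-equi}) shows that the measure is $\mu$. In particular $\mu$ is ergodic.

Finally, let $f\in L^2(\mu)$ have mean zero. Let $\sigma_f$ be its spectral measure and $\bar\sigma$ the average of $\sigma_f$ over rotations. By ergodicity $\bar\sigma(\{0\})=0$, so the Fourier transform of $\bar\sigma$ vanishes at infinity. If $\bar\sigma(N)=0$, then $\sigma_{f\circ A}(N)=0$ for almost every $A\in G$, hence for every $A$ by continuity. Thus $\sigma_f\ll\bar\sigma$, and the Fourier transform of $\sigma_f$ also vanishes at infinity.
\end{proof}

{\bf From here to the end of Section 5, $\om$ has a spectral gap.}

\subsection{Test functions.}
Let $\rho$ be a unitary representation of $G$ on a finite-dimensional space $V$, and let $\ell\ge0$. For $a\in\A$, let $\varphi_a:\R^d\to V$ be a Lipschitz function which vanishes outside $P_a$ and satisfies $|\varphi_a|\le1$. Put
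$$
f(\T)=\rho(A_\ell)\varphi_{a_\ell}(x_\ell),
$$
with $f(\T)=0$ if the origin is on the boundary of a tile of $\T_\ell$. We call $f$ a {\em test function} if $\int f\,d\mu=0$. The maps $x\mapsto f(\T-x)$ are uniformly Lipschitz. By the Peter--Weyl theorem, the coordinates of test functions span a dense subspace of the space $L^2_0(\mu)$ of functions with mean zero.

For $n\ge\ell$ define $F_n(a,\cdot):\R^d\to V$ to be zero outside $P_a$, and set $F_n(a,S_wz)=\rho(R_w)\varphi_{\tau(w)}(z)$ for $w\in W_{n-\ell}(a)$ and $z\in P_{\tau(w)}$. This is the function $f$ seen on a supertile scaled down to unit size:
\begin{equation}\label{eq-field}
f(\T-gz)=\rho(A_g)F_n(a,z)\qquad\mbox{for }(a,g)\in\T_n,\ z\in P_a .
\end{equation}
Its Lipschitz constant is at most $C\lam^n$. For $j\le n-\ell$,
\begin{equation}\label{eq-rec}
F_n(a,S_wz)=\rho(R_w)F_{n-j}(\tau(w),z)\qquad\mbox{for }w\in W_j(a),\ z\in P_{\tau(w)} .
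\end{equation}

\section{Correlations inside a supertile.}

Fix a test function $f$. For an affine map $h$ put
$$
c_n(a,h)=\frac1{\vol(P_a)}\int\la F_n(a,hz),F_n(a,z)\ra\,dz .
$$
When $h$ is the translation by $v$ we write $c_n(a,v)$. Note that $|c_n|\le1$.

\begin{theorem}\label{th-key}
For every $\ep>0$ there is $K$ such that $|c_n(a,h)|\le\ep$ for all $n\ge\ell$, all $a\in\A$ and all affine maps $h$ with
$$
K\lam^{-n}\le|h|\le1/K .
$$
\end{theorem}

\noindent{\em Scheme of the proof.} Seen from the small tiles, a short translation points in almost uniformly distributed directions. It can therefore resonate only with a sparse set of frequencies, and Lemma~\ref{lem-sparse} shows that such sets carry little of $F_n$. For a general affine map we compare its effect on parallel tiles. The two effects differ by a translation, so the Cauchy--Schwarz inequality reduces the problem to the first case. Lemma~\ref{lem-parallel} supplies enough parallel tiles.

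\medskip
We begin with a form of Bessel's inequality.

\begin{lemma}\label{lem-bessel}
Let $u,u_1,\ldots,u_M$ be vectors of norm at most one in a Hilbert space, and let $c>0$. If $|\la u_i,u\ra|\ge c$ for all $i$ and $|\la u_i,u_k\ra|\le c^2/2$ for $i\ne k$, then $M\le2/c^2$.
\end{lemma}

\begin{proof}
Multiply the $u_i$ by unimodular scalars so that $\la u_i,u\ra\ge c$. Then $M^2c^2\le\|\sum u_i\|^2\le M+M^2c^2/2$.
\end{proof}

Consider the normalized Fourier transform
$$
\wh F_n(a,\xi)=\frac1{\vol(P_a)}\int F_n(a,z)\chi_{-\xi}(z)\,dz .
$$
By (\ref{eq-rec}),
\begin{equation}\label{eq-fourier}
\wh F_n(a,\xi)=\sum_{w\in W_j(a)}p_w\,\chi_{-\xi}(y_w)\,\rho(R_w)\,\wh F_{n-j}(\tau(w),\lam^{-j}R_w^{-1}\xi).
\end{equation}
Take $j=n-\ell$ and $\xi=0$. By (\ref{eq-equi}) we get $\wh F_n(a,0)\to\int f\,d\mu=0$. The functions $\wh F_n(a,\cdot)$ are uniformly Lipschitz, so for each fixed $j$ formula (\ref{eq-fourier}) gives $|\wh F_n(a,\xi)|\le C\lam^{-j}|\xi|+o(1)$. Therefore
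\begin{equation}\label{eq-low}
\wh F_n(a,\cdot)\to0\quad\mbox{uniformly on bounded sets.}
\end{equation}

\begin{lemma}\label{lem-sparse}
For all $K,\ep>0$ there are $T$ and $n_0$ with the following property. If a measurable set $Z\subset\R^d$ meets every ball of radius $T$ in volume at most $K$, then
$$
\int_Z|\wh F_n(a,\xi)|^2\,d\xi\le\ep\qquad\mbox{for all }n\ge n_0,\ a\in\A .
$$
\end{lemma}

\begin{proof}
Let $j\ge1$ and $r\ge1$ be parameters, and put $T=\lam^j(r+1)$. By (\ref{eq-low}), the integral over $B_T(0)$ tends to zero as $n\to\infty$. So we may assume that $Z$ does not meet $B_T(0)$. Put
$$
H(b,\eta)=\sup_{|\eta'-\eta|\le1}|\wh F_{n-j}(b,\eta')|,\qquad
H_j(a,\eta)=\sum_{w\in W_j(a)}p_w\,H(\tau(w),R_w^{-1}\eta).
$$
Let $\beta$ be a smooth compactly supported function equal to one on all the $P_b$. Then $\wh F_{n-j}=\wh F_{n-j}*\wh\beta$, so $H$ is bounded by the convolution of $|\wh F_{n-j}|$ with a fixed integrable function. Hence $\|H\|_2\le C$ in $L^2(\A\times\R^d)$.

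Let $\bar H(\eta)$ be the average of $H$ over types and over the sphere of radius $|\eta|$. For fixed $\eta$, the operator $Q^j$ sends the function $(b,A)\mapsto H(b,A^{-1}\eta)$ to $(a,A)\mapsto H_j(a,A^{-1}\eta)$, and $\Pi$ sends it to $\bar H(\eta)$. Integrating over $\eta$, we obtain
\begin{equation}\label{eq-gap}
\|H_j-\bar H\|_2\le C\gamma_j,\qquad\|\bar H\|_2\le C .
\end{equation}

By (\ref{eq-fourier}), $|\wh F_n(a,\xi)|\le H_j(a,\eta)$ whenever $|\eta-\lam^{-j}\xi|\le1$. Averaging over such $\eta$ gives
$$
\int_Z|\wh F_n(a,\xi)|^2d\xi\le C\int m(\eta)H_j(a,\eta)^2\,d\eta,
\qquad m(\eta)=\vol\bigl(Z\cap B_{\lam^j}(\lam^j\eta)\bigr).
$$
We have $m\le K$, and $m(\eta)=0$ for $|\eta|\le r$. Let $\Sigma$ be a sphere about the origin of radius at least $r$, and let $\eta_0\in\Sigma$. A unit ball meets $\Sigma$ in area at most $C$. By Fubini's theorem, the integral of $m$ over the cap $\Sigma\cap B_r(\eta_0)$ is therefore at most $C\,\vol(Z\cap B_T(\lam^j\eta_0))\le CK$. The cap has area at least $r^{d-1}/C$. Averaging over $\eta_0$, we see that the mean of $m$ on $\Sigma$ is at most $CKr^{1-d}$.

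Since $\bar H$ is radial, (\ref{eq-gap}) now yields
$$
\int mH_j^2\le2\int m\,(H_j-\bar H)^2+2\int m\bar H^2\le CK(\gamma_j^2+r^{1-d}).
$$
Here $C$ does not depend on $j$, $r$ or $n$. It remains to take $j$ and $r$ large.
\end{proof}

Call two paths $w,w'\in W_j(a)$ {\em parallel} if $\tau(w)=\tau(w')$ and $R_w=R_{w'}$. For a linear subspace $E\subset\R^d$ put
$$
b_j(a,E)=\sum_{\C}\ \max_{y\in\R^d}\ \sum_{w\in\C,\ y_w\in y+E}p_w ,
$$
where $\C$ runs over the classes of parallel paths in $W_j(a)$.

\begin{lemma}\label{lem-parallel}
If $E\ne\R^d$, then $b_j(a,E)\to0$ as $j\to\infty$.
\end{lemma}

\begin{proof}
We first find two distinct parallel paths. Fix faces $\Delta_1\subset\cdots\subset\Delta_d=P_a$ with $\dim\Delta_i=i$. Among the polytopes $t=S_wP_{\tau(w)}$ with $w\in W_k(a)$, consider those for which $\dim(t\cap\Delta_{i'})=i'$ for all $i'\ge i$. By downward induction on $i$, they cover $\Delta_i$. For $i=1$ their number therefore tends to infinity with $k$. For each of them, the sets $t\cap\Delta_i$ form a flag of faces of $t$. So $R_w$ maps one of finitely many complete flags of linear subspaces to a fixed flag, and it belongs to a finite set independent of $k$. Hence, for some $k$, there are distinct parallel paths $\alpha,\alpha'\in W_k(a)$. We have $p_\alpha=p_{\alpha'}$ and $z:=y_\alpha-y_{\alpha'}\ne0$.

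Cut $w\in W_j(a)$ into blocks of length $k$ and a shorter remainder. Call a block {\em free} if it equals $\alpha$ or $\alpha'$ and $R_{\tilde w}z\notin E$, where $\tilde w$ is the part of $w$ before the block. Let $M(w)$ be the number of free blocks.

By (\ref{eq-equi}) there is a multiple $k'$ of $k$ such that, for each $b$, the vectors $R_{w'}z$ with $w'\in W_{k'}(b)$ and $\tau(w')=a$ span $\R^d$. So every path whose length is a multiple of $k$ can be continued by $k'+k$ edges in such a way that the last block is free. These continuations have probability bounded below. Thus $M(w)\to\infty$ in probability as $j\to\infty$.

Exchanging $\alpha$ and $\alpha'$ in a free block preserves $p_w$, the parallel class of $w$, and the positions of the free blocks. It changes $y_w$ by a vector outside $E$ which does not depend on the other exchanges. Choose a linear functional which vanishes on $E$ and on none of these $M=M(w)$ vectors. Erd\H os's lemma \cite{Er} says that a sum of $M$ non-zero real numbers with independent uniform signs takes any given value with probability at most $2^{-M}\binom M{\lfloor M/2\rfloor}\le(M+1)^{-1/2}$. So, of the $2^M$ paths obtained from $w$ by exchanges, at most this proportion have their point $y$ in a given coset of $E$. Consequently
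$$
b_j(a,E)\le\sum_{w\in W_j(a)}p_w\,(M(w)+1)^{-1/2}\longrightarrow0 . \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-key}]
Fix $a$ and a sequence of pairs $(n,h)$ with $|h|\to0$ and $\lam^n|h|\to\infty$. We must show that $c_n(a,h)\to0$, and we may assume that $|c_n(a,h)|$ converges. All limits below are taken along this sequence or its subsequences. Write $h(z)=Lz+v$ and $\theta=\|L-I\|$.

For $w\in W_j(a)$, the map $h_w=S_w^{-1}hS_w$ is
\begin{equation}\label{eq-hw}
h_w(z)=R_w^{-1}LR_wz+\lam^jR_w^{-1}\bigl((L-I)y_w+v\bigr).
\end{equation}
The points of $S_wP_{\tau(w)}$ which $h$ moves out of this polytope have relative measure $O(\lam^j|h|)$. By (\ref{eq-rec}), for $j\le n-\ell$,
\begin{equation}\label{eq-sub}
c_n(a,h)=\sum_{w\in W_j(a)}p_w\,c_{n-j}(\tau(w),h_w)+O(\lam^j|h|).
\end{equation}

\medskip
\underline{\em Step 1.} Suppose that $L=I$. Fix $\delta\in(0,1)$ and define $j$ by $\delta/\lam<\lam^j|v|\le\delta$. Then $j\to\infty$ and $n-j\to\infty$. We may assume that $\lam^jv$ converges. For $b\in\A$, let $\nu_b$ be the measure which puts mass $p_w$ at $\lam^jR_w^{-1}v$ for each $w\in W_j(a)$ ending at $b$. Put $\wh\nu_b(\xi)=\int\chi_\xi\,d\nu_b$. By (\ref{eq-sub}) and Plancherel's theorem,
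\begin{equation}\label{eq-planch}
c_n(a,v)=\sum_{b\in\A}\vol(P_b)\int|\wh F_{n-j}(b,\xi)|^2\,\wh\nu_b(\xi)\,d\xi+O(\delta).
\end{equation}

By (\ref{eq-equi}), $\nu_b$ converges weakly to $\kappa(b)\sigma$, where $\sigma$ is the uniform probability measure on a sphere of positive radius. Choose $r$ such that $|\wh\sigma(\eta)|\le\delta^2/4$ for $|\eta|\ge r$. For any fixed $T$, we eventually have
$$
|\wh\nu_b(\eta)|\le\delta^2/2\qquad\mbox{for }r\le|\eta|\le2T .
$$
Let $Z_b=\{\xi:|\wh\nu_b(\xi)|\ge\delta\}$. Apply Lemma~\ref{lem-bessel} to the characters $\chi_\xi$ and the constant function in $L^2(\nu_b)$. It shows that a ball of radius $T$ contains at most $2/\delta^2$ points of $Z_b$ at mutual distances at least $r$. So $Z_b$ meets every such ball in volume at most $2\delta^{-2}\vol(B_r(0))$.

This bound does not depend on $T$. By Lemma~\ref{lem-sparse}, the contribution of $Z_b$ to (\ref{eq-planch}) tends to zero. The complement contributes $O(\delta)$. Hence $\lim|c_n(a,v)|\le C\delta$, and $\delta$ is arbitrary.

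\medskip
\underline{\em Step 2.} Suppose that $\lam^n\theta$ stays below a constant $C_1$. Then $\lam^n|v|\to\infty$. Fix $j$ and put $u_w=h_w(0)$. On $P_{\tau(w)}$ the map $h_w$ is within $C\theta$ of the translation by $u_w$. The Lipschitz bound for $F_{n-j}$ gives
$$
|c_{n-j}(\tau(w),h_w)-c_{n-j}(\tau(w),u_w)|\le CC_1\lam^{-j}.
$$
By (\ref{eq-hw}), $|u_w|\to0$ and $\lam^{n-j}|u_w|\to\infty$, so Step 1 applies to $u_w$. Now (\ref{eq-sub}) gives $\lim|c_n(a,h)|\le CC_1\lam^{-j}$, and $j$ is arbitrary.

\medskip
\underline{\em Step 3.} Suppose that $\lam^n\theta\to\infty$. We may assume that $(L-I)/\theta$ converges. The limit is non-zero, so its kernel $E$ is a proper subspace. Fix $j$ and a class $\C\subset W_j(a)$ of parallel paths ending at $b$. For $w,w'\in\C$, formula (\ref{eq-hw}) shows that
$$
h_w(z)=h_{w'}(z)+u_{ww'},\qquad u_{ww'}=\lam^jR_w^{-1}(L-I)(y_w-y_{w'}).
$$
The Cauchy--Schwarz inequality and a change of variables give
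\begin{align*}
\Bigl|\sum_{w\in\C}p_w\,c_{n-j}(b,h_w)\Bigr|^2
&\le\frac1{\vol(P_b)}\int\Bigl|\sum_{w\in\C}p_w\,F_{n-j}(b,h_wz)\Bigr|^2dz\\
&=\frac1{|\det L|}\sum_{w,w'\in\C}p_wp_{w'}\,c_{n-j}(b,u_{ww'}).
\end{align*}
If $y_w-y_{w'}\notin E$, then $|u_{ww'}|\to0$ and $\lam^{n-j}|u_{ww'}|\to\infty$, so the corresponding term tends to zero by Step 1. The remaining terms add up to at most
$$
\Bigl(\sum_{w'\in\C}p_{w'}\Bigr)\ \max_y\sum_{w\in\C,\ y_w\in y+E}p_w .
$$
Also $\det L\to1$. Take square roots, sum over $\C$, and use the Cauchy--Schwarz inequality again. By (\ref{eq-sub}) we get $\lim|c_n(a,h)|\le b_j(a,E)^{1/2}$ for every $j$. Lemma~\ref{lem-parallel} finishes the proof.
\end{proof}

\section{Joinings with an arbitrary action.}

Theorem~\ref{th-key} implies that a supertile can correlate with a given function only in boundedly many positions, up to errors comparable with the size of one tile.

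\begin{lemma}\label{lem-few}
Let $f$ be a test function, let $c>0$, and let $\K\subset\Sim$ be compact. There are $M_0$ and $K$ with the following property. For all $n\ge\ell$, all $a\in\A$ and every measurable $\Psi:\R^d\to V$ with $|\Psi|\le1$, the set of $g\in\K$ satisfying
\begin{equation}\label{eq-corr}
\Bigl|\int\la\rho(A_g)F_n(a,z),\Psi(gz)\ra\,dz\Bigr|\ge c
\end{equation}
is covered by $M_0$ balls of radius $K\lam^{-n}$.
\end{lemma}

\begin{proof}
The functions $u_g(x)=\rho(A_g)F_n(a,g^{-1}x)$, $g\in\K$, are supported in a fixed ball. We work in $L^2$ of this ball, with normalized measure. Condition (\ref{eq-corr}) gives $|\la u_g,\Psi\ra|\ge c_1$, where $c_1>0$ depends only on $c$ and $\K$.

For $g,g'\in\K$ put $h=g^{-1}g'$. Then $|h|$ is comparable with $\dist(g,g')$, and $|\la u_g,u_{g'}\ra|$ is at most a constant times $|c_n(a,h)|+|h|$. By Theorem~\ref{th-key}, there is $K$ such that
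$$
|\la u_g,u_{g'}\ra|\le c_1^2/2\qquad\mbox{whenever }K\lam^{-n}\le\dist(g,g')\le1/K .
$$
Cover $\K$ by finitely many sets of diameter at most $1/K$. By Lemma~\ref{lem-bessel}, each of them contains at most $2/c_1^2$ solutions of (\ref{eq-corr}) at mutual distances at least $K\lam^{-n}$.
\end{proof}

Let $(Y,\nu)$ be as in Theorem A. For $s>0$, let $Y^s$ denote the same space with the action $y\mapsto y-sx$. In the next statement we fix a test function $f$, a measurable $\psi:Y\to V$ with $|\psi|\le1$, a number $c>0$, and a compact interval $I_0\subset(0,\infty)$.

\begin{lemma}\label{lem-orbits}
There is $M$ such that the following holds for every $y\in Y$. Suppose that $s_1,\ldots,s_M\in I_0$, and that $\T^1,\ldots,\T^M$ are regular hierarchies with
\begin{equation}\label{eq-liminf}
\liminf_{n\to\infty}\ \frac1{\vol(t_n(\T^i))}\Bigl|\int_{t_n(\T^i)}\la f(\T^i-x),\psi(y-s_ix)\ra\,dx\Bigr|>c .
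\end{equation}
Then there are $i\ne k$ such that $s_i=s_k$ and $\T^k$ is a translate of $\T^i$.
\end{lemma}

\begin{proof}
Let $(a^i_n,A^i_n,x^i_n)$ be the coordinates of $\T^i$. The maps $g^i_n(z)=s_iA^i_n(z-x^i_n)$ lie in a compact set determined by $I_0$. By (\ref{eq-field}), for large $n$ they satisfy (\ref{eq-corr}) with $a=a_n^i$, with $\Psi(x)=\psi(y-\lam^nx)$, and with $c\min_a\vol(P_a)$ in place of $c$.

Take $M>|\A|M_0$. For each large $n$ there are then $i\ne k$ with $a^i_n=a^k_n$ and $\dist(g^i_n,g^k_n)\le2K\lam^{-n}$. The same pair works for infinitely many $n$. For this pair $s_i=s_k$, and both $A^i_n-A^k_n$ and $x^i_n-x^k_n$ are $O(\lam^{-n})$ along these $n$. The rigid motion carrying $t_n(\T^i)$ to $t_n(\T^k)$ is
$$
h_n(x)=A^k_n(A^i_n)^{-1}x+\lam^nA^k_n(x^i_n-x^k_n).
$$
Along a subsequence it converges to a translation $h$.

Let $t$ be a tile of $\T^i_m$. By regularity, $t\subset t_n(\T^i)$ for large $n$, and then $h_nt\in\T^k_m$. Since $\T^k_m$ is locally finite, $ht\in\T^k_m$. Thus $h\T^i=\T^k$.
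\end{proof}

For a joining $J$ of $Y^s$ and $X$, let $J_u$ be its image under $(y,\T)\mapsto(y,\T-u)$. We call $J_u$ a {\em translate} of $J$. Note that
\begin{equation}\label{eq-free}
J_u=J\ \mbox{ for some }u\ne0\quad\Longrightarrow\quad J=\nu\times\mu .
\end{equation}
Indeed, in that case $\int\phi(y)f_0(\T-ku)\,dJ$ does not depend on the integer $k$. For $f_0\in L^2_0(\mu)$ and $\phi\in L^2(\nu)$ it tends to zero, by mixing.

Fix a countable family of bounded functions $\phi$ which is dense in $L^2(\nu)$. Fix also a countable family of coordinates $f_0$ of test functions whose span is dense in $L^2_0(\mu)$. Say that $(y,\T)$ is {\em generic} for $J$ if, for all these functions and all $u\in\Q^d$, the averages of $\phi(y-sx)f_0(\T-u-x)$ over $x\in B_r(0)$ converge to $\int\phi\otimes f_0\,dJ_u$ as $r\to\infty$. The convergence then holds for all $u\in\R^d$, because $f_0$ is uniformly Lipschitz along orbits. If $J$ is ergodic, almost every point is generic by the pointwise ergodic theorem \cite{Wi}. For two joinings $J,J'$ with the same $s$, the definition gives:
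\begin{equation}\label{eq-generic}
\begin{gathered}
\mbox{if $(y,\T)$ is generic for $J$ and $(y,\T-u)$ is generic for $J'$,}\\
\mbox{then $J'=J_u$.}
\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem A]
Let $J\ne\nu\times\mu$ be an ergodic joining. There are $f$, $\psi$ and $c>0$ with $|\int\la f,\psi\ra\,dJ|>c$. Consider the set of generic points $(y,\T)$ for which $\T$ is regular and (\ref{eq-liminf}) holds with $s=1$. It has full measure by Lemma~\ref{lem-avg}.

Suppose that its fibre over some $y$ contains $M$ distinct hierarchies. By Lemma~\ref{lem-orbits}, two of them differ by a translation $u\ne0$. Then $J_u=J$ by (\ref{eq-generic}), contrary to (\ref{eq-free}). So every fibre has fewer than $M$ points.
\end{proof}

The same argument limits the number of joinings.

\begin{proposition}\label{prop-finite}
Let $f,\psi,c,I_0$ and $M$ be as in Lemma~\ref{lem-orbits}. For $i\le M$, let $s_i\in I_0$, and let $J^i$ be an ergodic joining of $Y^{s_i}$ and $X$ with $|\int\la f,\psi\ra\,dJ^i|>c$. Then there are $i\ne k$ such that $s_i=s_k$ and $J^k$ is a translate of $J^i$.
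\end{proposition}

\begin{proof}
All the $J^i$ have marginal $\nu$ on $Y$. So for $\nu$-almost every $y$ we can choose regular hierarchies $\T^i$ such that $(y,\T^i)$ is generic for $J^i$ and (\ref{eq-liminf}) holds. Apply Lemma~\ref{lem-orbits} and (\ref{eq-generic}).
\end{proof}

\section{Invariant measures on products.}

Let $\om'$ be a second substitution in $\R^d$ with a spectral gap. Primes denote the objects attached to it. By unique ergodicity, the invariant probability measures on $X'\times X$ are exactly the joinings of $\mu'$ and $\mu$.

\subsection{Overlaps.}
Suppose that the interiors of the tiles $(a',g')$ and $(a,g)$ meet. Their {\em overlap class} is the triple $o=(a',a,h)$ with $h=(g')^{-1}g$. It does not change when a similarity is applied to both tiles. We put
$$
P_o=P'_{a'}\cap hP_a,\qquad\vol(o)=\vol(h^{-1}P_o).
$$

Suppose now that $\lam^p=(\lam')^q$ and that $h$ is a rigid motion. Subdividing the two tiles $q$ and $p$ times, respectively, cuts $P_o$ into the polytopes $S'_{w'}P_{\tilde o}$. Here $\tilde o$ runs over those triples
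$$
\tilde o=\bigl(\tau(w'),\,\tau(w),\,(S'_{w'})^{-1}hS_w\bigr),\qquad w'\in W'_q(a'),\ w\in W_p(a),
$$
which are overlap classes. A set $\Ov$ of such classes is {\em closed} if it contains every $\tilde o$ arising from an $o\in\Ov$. A finite closed set is thus the set of types of a substitution with expansion factor $\lam^p$. A regular hierarchy of this substitution is the superposition of a regular hierarchy of $\om'$ and one of $\om$.

\begin{definition}
The substitutions $\om$ and $\om'$ are {\em commensurable} if there are $p,q\ge1$ with $\lam^p=(\lam')^q$ for which a non-empty finite closed set of overlap classes exists.
\end{definition}

\subsection{Two factors.}

\begin{proof}[Proof of Theorem B]
We use Section 4 with $Y=X'$. Choose $f$, $\psi$ and $c>0$ with $|\int\la f,\psi\ra\,dJ|>c$. By approximation, we may assume that $\psi(\T')$ depends only on $t_{\ell'}(\T')$ for some $\ell'$.

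\medskip
\underline{\em Step 1: rotations.} For a rigid motion $h$, let $hJ$ be the image of $J$ under $(\T',\T)\mapsto(A_h\T',h\T)$. This is again an ergodic joining, and it depends continuously on $h$. The stabilizer $\Gamma$ of $J$ is a closed group of rigid motions. By (\ref{eq-free}), the map $h\mapsto A_h$ is injective on $\Gamma$. Let $\bar\Gamma\subset G$ be its image, which is $\sigma$-compact.

For $A$ in a neighbourhood $U$ of the identity in $G$, we have $|\int\la f,\psi\ra\,d(AJ)|>c$. If $AJ$ is a translate of $\tilde AJ$, then $\tilde A^{-1}A\in\bar\Gamma$. By Proposition~\ref{prop-finite}, finitely many cosets of $\bar\Gamma$ therefore cover $U$. So $\bar\Gamma$ has positive Haar measure, is open, and equals $G$ by connectedness.

By the open mapping theorem, $\Gamma$ is compact, so it has a fixed point. Hence $\Gamma$ is the group of all rotations about this point. Replacing $J$ by a translate, we may assume that $J$ is invariant under $G$.

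Choose $f,\psi,c$ as before for this translate. We have $f(A\T)=\rho(A)f(\T)$. Replacing $\psi(\T')$ by $\int_G\rho(A)^{-1}\psi(A\T')\,dA$ does not change $\int\la f,\psi\ra\,dJ$, so we may also assume that $\psi(A\T')=\rho(A)\psi(\T')$. For $m\ge\ell'$ there are then functions $\Psi_m(a',\cdot)$, bounded by one and vanishing outside $P'_{a'}$, such that
\begin{equation}\label{eq-psi}
\psi(\T'-g'z)=\rho(A_{g'})\Psi_m(a',z)\qquad\mbox{for }(a',g')\in\T'_m\mbox{ and a.e. }z\in P'_{a'} .
\end{equation}

\medskip
\underline{\em Step 2: there are few overlaps at high levels.} For each $n$ define $n'$ by the condition
$$
s_n:=\lam^n/(\lam')^{n'}\in[1,\lam').
$$
Let $o_n=(a'_{n'},a_n,h_n)$ be the overlap class of $t_{n'}(\T')$ and $t_n(\T)$. The maps $h_n$ lie in a fixed compact subset of $\Sim$. A tile of $\T_n$ meets boundedly many tiles of $\T'_{n'}$, so Lemma~\ref{lem-avg}, with the cells $t_n(\T)$, gives
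\begin{equation}\label{eq-thin}
J\{\vol(o_n)<\ep\}\le C\ep .
\end{equation}

Now use Lemma~\ref{lem-avg} with the cells $t_{n'}(\T')\cap t_n(\T)$. By (\ref{eq-field}) and (\ref{eq-psi}), almost everywhere
$$
\frac1{\vol(o_n)}\int\la\rho(A_{h_n})F_n(a_n,z),\Psi_{n'}(a'_{n'},h_nz)\ra\,dz\ \longrightarrow\ \int\la f,\psi\ra\,dJ .
$$
Fix $\ep>0$ and apply Lemma~\ref{lem-few} to each pair of types, with $c\ep$ in place of $c$. We obtain numbers $M_\ep,K_\ep$ and sets $U_n\subset\Sim$, each a union of $M_\ep$ balls of radius $K_\ep\lam^{-n}$, such that
\begin{equation}\label{eq-cluster}
J\{\vol(o_n)\ge\ep,\ h_n\notin U_n\}\longrightarrow0 .
\end{equation}

\medskip
\underline{\em Step 3: renormalization.} Let $J^n$ be the image of $J$ under $(\om')^{-n'}\times\om^{-n}$. By (\ref{eq-comm}), it is an ergodic joining of $(X')^{s_n}$ and $X$. It is invariant under $G$, and it is not the product measure.

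Under $J^n$, the relative orientation $(A'_0)^{-1}A_0$ has the law that $A_{h_n}$ has under $J$. By (\ref{eq-thin}) and (\ref{eq-cluster}), every weak limit of these laws has an atom. In particular they do not converge to Haar measure. It follows that there are a test function $f_1$, a function $\psi_1$ with $|\psi_1|\le1$, and $c_1>0$ such that
$$
\Bigl|\int\la f_1,\psi_1\ra\,dJ^n\Bigr|>c_1\qquad\mbox{for infinitely many }n .
$$
Indeed, otherwise density would give $\int\phi'\otimes\phi\,dJ^n\to\int\phi'\,d\mu'\int\phi\,d\mu$ for all square integrable $\phi',\phi$. Then $A'_0$ and $A_0$ would be asymptotically independent and uniform.

By Proposition~\ref{prop-finite}, there are $n<m$ and $u\in\R^d$ with $s_n=s_m$ and $J^m=(J^n)_u$. Both measures are $G$-invariant, so $(J^n)_{Au}=(J^n)_u$ for every $A\in G$. By (\ref{eq-free}) we get $Au=u$ for all $A$, that is, $u=0$.

Put $p=m-n$ and $q=m'-n'$. The equality $s_n=s_m$ says that $\lam^p=(\lam')^q$. The equality $J^m=J^n$ says that $J$ is invariant under $(\om')^q\times\om^p$. This proves (i).

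\medskip
\underline{\em Step 4: the set of overlaps.} If $n=kp$, then $n'=kq$. By (i), the law $\vartheta$ of $o_{kp}$ does not depend on $k$. By (\ref{eq-cluster}), the restriction of $\vartheta$ to $\{\vol(o)\ge\ep\}$ is carried, up to an arbitrarily small mass, by a bounded number of arbitrarily small balls. Hence it has finite support.

So $\vartheta$ is purely atomic. Let $\Ov$ be its set of atoms. The intersection of two overlapping tiles has a rational interior point. By invariance, for almost every pair and every $k$, all overlaps of $\T'_{kq}$ and $\T_{kp}$ therefore have their classes in $\Ov$. This proves (ii), and shows that $\Ov$ is closed.

Suppose that $\om'$ has FPC; the other case is symmetric. There is $\ep_0>0$ such that every tile $t\in\T_0$ overlaps some tile $t'\in\T'_0$ in volume at least $\ep_0$. By (ii), there are finitely many possibilities for the position of $t$ relative to $t'$. By FPC, the other tiles of $\T'_0$ which meet $t$ have finitely many possible positions relative to $t'$. Hence $\Ov$ is finite.

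For $o,\tilde o\in\Ov$, let $r_k(o,\tilde o)$ be the proportion of the volume of $P_o$ occupied by pieces of class $\tilde o$ after $k$ subdivisions. Lemma~\ref{lem-avg} gives $r_k(o_{kp},\tilde o)\to\vartheta(\tilde o)$ almost everywhere. Since $o_{kp}$ equals $o$ with a fixed positive probability, $r_k(o,\tilde o)\to\vartheta(\tilde o)>0$. So the substitution on $\Ov$ is primitive, with stationary distribution $\vartheta$.

Finally, consider the overlap of level $k$ containing the origin. Its type has law $\vartheta$. Given the type, its orientation is uniform, by (i). Given both, the position of the origin is uniform, by Lemma~\ref{lem-avg}. These properties characterize the canonical measure (Lemma~\ref{lem-mu}), which proves (iii).
\end{proof}

\begin{corollary}\label{cor-disjoint}
If $\log\lam/\log\lam'$ is irrational, then $X'\times X$ is uniquely ergodic. If $\om$ or $\om'$ has FPC, then $X'\times X$ is uniquely ergodic if and only if $\om$ and $\om'$ are not commensurable.
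\end{corollary}

\begin{proof}
In view of Theorem B, we only need to produce a second invariant measure from a finite closed set of overlap classes. Pass to a minimal closed subset and to a power of its substitution, as in \cite[Section 2]{CS}. This gives a primitive substitution on a set of overlap classes. Its canonical measure defines an invariant measure on $X'\times X$ under which $(A'_0)^{-1}A_0$ takes finitely many values. That measure is not the product.
\end{proof}

\begin{corollary}\label{cor-maps}
Let $\Theta:(X',\mu')\to(X,\mu)$ be a measurable factor map of the translation actions. Then $\Theta$ is finite-to-one modulo null sets. After composition with a translation, it satisfies
$$
\Theta\circ A=A\circ\Theta\quad(A\in G),\qquad\Theta\circ(\om')^q=\om^p\circ\Theta
$$
almost everywhere, for some $p,q\ge1$ with $\lam^p=(\lam')^q$. If $\om$ or $\om'$ has FPC, this map is finitary: almost every $\T'$ has a supertile containing the origin which determines $t_0(\Theta\T')$, modulo null sets.
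\end{corollary}

\begin{proof}
The graph of $\Theta$ carries an ergodic joining which is not the product. The first assertion is Theorem A for $\om'$, with $Y=X$. The second is Theorem B(i).

Assume FPC. By Theorem B(iii), given $t_{kq}(\T')$, the conditional probability of each possible value $o$ of $o_{kp}$ is proportional to $\vartheta(o)/\vol(o)$. So it is at least some $\delta>0$ independent of $k$. The tile $t_{kq}(\T')$ and the class $o_{kp}$ together determine $o_0$. Hence the conditional probability of any value of $o_0$ given $t_{kq}(\T')$ is either $1$ or at most $1-\delta$.

But $o_0$ is a function of $\T'$. By martingale convergence, the conditional probability of its actual value tends to $1$. It therefore equals $1$ for large $k$.
\end{proof}

\subsection{Several factors.}

\begin{lemma}\label{lem-three}
Let $Y_1$ and $Y_2$ be measure-preserving actions of $\R^d$ on standard probability spaces, with $Y_1$ mixing. If the three coordinates of an ergodic joining $J$ of $Y_1$, $Y_2$ and $X$ are pairwise independent, then $J$ is the product measure.
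\end{lemma}

\begin{proof}
Suppose not. View $J$ as a joining of $Y=Y_1\times Y_2$ and $X$, and choose $f,\psi,c$ with $|\int\la f,\psi\ra\,dJ|>c>0$. Translating only the first coordinate by a vector $v$ gives another ergodic joining of $Y$ and $X$. It satisfies the same inequality if $v$ is small. By Proposition~\ref{prop-finite}, two different vectors $v$ give joinings which are translates of each other. Thus $J$ is invariant under a map
$$
(y_1,y_2,\T)\mapsto(y_1-v_0,\ y_2,\ \T-u),\qquad v_0\ne0 .
$$

If $u\ne0$, this map is ergodic on $Y_1\times X$, by mixing, and it is the identity on $Y_2$. By the mean ergodic theorem, $y_2$ is then independent of $(y_1,\T)$. If $u=0$, the same argument shows that $y_1$ is independent of $(y_2,\T)$. In both cases $J$ is the product, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem C]
Write $X_i=X_{\om_i}$. All marginals of $J$ are ergodic. We first note that a pairwise independent set of coordinates is independent. This follows by induction on their number: apply Lemma~\ref{lem-three} with $Y_1$ the first coordinate, $X$ the last, and $Y_2$ the product of the others.

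Write $i\sim j$ if $i=j$ or if these two coordinates are not independent. By Theorem A, each of the two then determines the other up to finitely many possibilities. Conversely, this property rules out independence, because the measures $\mu_{\om_i}$ have no atoms. So $\sim$ is an equivalence relation, and its classes will be the blocks. Choose one representative in each block. The representatives are pairwise independent, hence independent.

Let $J_D$ be the marginal on a block $D$ with representative $i$. Its conditional measures over $X_i$ have finite support. By ergodicity, they are uniform on a constant number $N$ of points. Suppose that $J_D$ has an eigenfunction with eigenvalue $\xi\in\R^d$. The product of its values at the $N$ points of a fibre is an eigenfunction of $X_i$ with eigenvalue $N\xi$, so $\xi=0$. Thus each $J_D$ is weakly mixing, and $\prod_DJ_D$ is ergodic.

The measures $J$ and $\prod_DJ_D$ have the same marginal on the representatives. Over it, the conditional measures of $J$ are carried by the atoms of those of $\prod_DJ_D$. Hence $J\ll\prod_DJ_D$, and ergodicity gives equality.
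\end{proof}

\section{Examples and concluding remarks}

\begin{example}[Quaquaversal tilings]
The substitution of \cite{CR} has one prototile, a prism of height $1$ over the right triangle with sides $1,\sqrt3,2$. It has $\lam=2$ and eight children. The rotations have algebraic entries and generate a dense subgroup of $\SO(3)$. The spectrum of $Q$ was studied numerically in \cite{DSW}, and the gap was established in \cite{BG}; it is also a case of Proposition~\ref{prop-gap}. So Theorems A, B and C apply to the quaquaversal tilings.
\end{example}

\begin{example}\label{ex-cubes}
Let $d=3$ or $d\ge5$. Let $\Delta$ be a right triangle with integer legs $k,l$ along the first two axes and integer hypotenuse $r$. Let $\lam$ be a multiple of $r$. The prototiles are the cube $P_1=[0,1]^d$ and the prism $P_2=\Delta\times[0,1]^{d-2}$. Both have a mirror symmetry, so every congruent copy of them is a rigid copy.

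Cut $\lam P_1$ into unit cubes, and replace one $k\times l\times1\times\cdots\times1$ box by two prisms. Orient the remaining cubes so that their orientations generate the rotation group of the cube.

The altitude cuts $\lam\Delta$ into triangles congruent to $(\lam k/r)\Delta$ and $(\lam l/r)\Delta$. Cut these into copies of $\Delta$ by lines parallel to their sides. This gives a decomposition of $\lam P_2$ into prisms. Choose two of them which form a box, and replace them by $kl$ unit cubes.

This substitution is primitive and its rotations are rational. The closed paths at the type $1$ generate a group which contains the rotations of the cube. It also contains the rotation of a coordinate plane by an acute angle of $\Delta$, which has infinite order. The closure of the group thus contains all rotations of all coordinate planes, so it is $G$. By Proposition~\ref{prop-gap} there is a spectral gap.

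Letting $\lam$ run over the primes congruent to $1$ modulo $4$, we obtain infinitely many systems in each of these dimensions. By Corollary~\ref{cor-disjoint} and Theorem C, every finite product of distinct ones is uniquely ergodic.
\end{example}

\subsection{Concluding remarks.}
\begin{enumerate}
\item[1.] A horocycle flow is isomorphic to all of its positive rescalings, and here the analogy stops. Apply Proposition~\ref{prop-finite} to countably many choices of $f,\psi,c,I_0$. It shows that, for any ergodic $Y$, the system $X_\om$ is disjoint from $Y^s$ for all but countably many $s$. It also shows that $Y$ and $X_\om$ have only countably many ergodic joinings up to translation.

\item[2.] The spectral gap itself was used only in Lemma~\ref{lem-sparse}; elsewhere (\ref{eq-equi}) was enough. In the plane there is never a gap, because $\SO(2)$ is abelian. Do Theorems A and B hold for the pinwheel tiling? For $d=4$, and for rotations with transcendental entries, we have left the gap as a hypothesis.

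\item[3.] The infinite invariant measures of non-primitive substitutions are compared in \cite{CS} with those of horocycle flows in infinite volume. Joinings of the latter were classified by Mohammadi and Oh \cite{MO}. Is there a version of Theorem B for such measures?
\end{enumerate}

\section{Appendix: The spectral gap.}

We use the following theorem, due to Bourgain and Gamburd \cite{BG} for $d=3$ and to Benoist and de Saxc\'e \cite{BS} for all compact simple Lie groups.

\begin{theorem}\label{th-BG}
Let $d=3$ or $d\ge5$. Consider a finitely supported symmetric probability measure on $G$ whose support consists of matrices with algebraic entries and generates a dense subgroup. Then convolution by this measure has norm less than one on $L^2_0(G)$.
\end{theorem}

\begin{proposition}\label{prop-gap}
Let $d=3$ or $d\ge5$, and let $\om$ be a primitive substitution whose rotations $R_e$ have algebraic entries. Suppose that the rotations $R_w$ of the closed paths at some type $a$ generate a dense subgroup of $G$. Then $\om$ has a spectral gap.
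\end{proposition}

\begin{proof}
Let $\Lambda_n$ be the set of closed paths of length $n$ at $a$. Let $H_n$ be the closed subgroup generated by the elements $R_wR_{w'}^{-1}$ with $w,w'\in\Lambda_n$. Adding a fixed path $w_0\in\Lambda_k$ at the end or at the beginning shows that
$$
H_n\subset H_{n+k},\qquad R_{w_0}H_nR_{w_0}^{-1}\subset H_{n+k}.
$$
Since $\Lambda_k$ is non-empty for all large $k$, the groups $H_n$ form a directed family. Let $H$ be the closure of their union.

The set of $A$ with $AHA^{-1}\subset H$ is a closed subsemigroup of a compact group, hence a subgroup. It contains every $R_{w_0}$, so $H$ is normal. For closed paths $w,w'$, the paths $ww'$ and $w'w$ have the same length, so $G/H$ is abelian. Thus $H=G$.

The identity components of the $H_n$ stabilize, and their limit is normalized by a dense subgroup. It is therefore $G$ or trivial. In the second case all $H_n$ are finite. By Jordan's theorem there is then $N\ge1$ such that the $N$-th powers of any two elements of $\bigcup H_n$ commute. The same would hold in $G$, which is false. So $H_n=G$ for some $n$.

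For this $n$, consider the operator $S\phi(A)=\sum_{w\in\Lambda_n}p_w\,\phi(AR_w)$ on $L^2_0(G)$. Theorem~\ref{th-BG}, applied to the normalization of $SS^*$, gives $\|S\|<\sum_{w\in\Lambda_n}p_w$.

By primitivity there is $m$ such that any two types $b,b'$ are joined by a path of length $m-n$ through $a$. Insert the paths of $\Lambda_n$ at this visit to $a$. We see that, for some $\delta>0$, the $(b,b')$ entry of $Q^m$ has norm on $L^2_0(G)$ at most $1-\delta$ times the $m$-step transition probability from $b$ to $b'$. The transition matrix has norm one on $L^2(\kappa)$. Hence $\|Q^m\|\le1-\delta$ on $L^2(\kappa)\otimes L^2_0(G)$. The orthogonal complement of this invariant subspace consists of the functions of the type alone, and on it $Q^j\to\Pi$ by primitivity.
\end{proof}

\end{document}
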